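\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,lmodern}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Universal spectral multipliers]{Universal spectral multipliers and the Laplacian with drift on the line}
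\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe, up to a Dini condition, the functions that are $L^p$ spectral multipliers of every generator of a symmetric contraction semigroup. On each dyadic range of Mellin frequencies, the universal multiplier norm is equivalent to the supremum of the multiplier norms for the dilates of a single operator, the Laplacian with drift on the line. It is also equivalent to a Fourier multiplier norm of the boundary values on short intervals. As a consequence we find the critical boundary smoothness in every $L^v$ scale, $2\le v\le\infty$. The critical H\"older exponent is $\frac12|\frac1p-\frac12|$. The main tool is an $\ell^p$ decoupling inequality for spectral windows on the boundary of the critical sector.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $(X,\mu)$ be a $\sigma$-finite measure space. A \emph{symmetric contraction generator} is a nonnegative selfadjoint operator $\cL$ on $L^2(X)$ such that $e^{-t\cL}$ is a contraction on $L^r(X)$ for all $t>0$ and $1\le r\le\infty$. For a bounded continuous function $m$ on $(0,\infty)$, define $m(\cL)$ by the spectral theorem, with $m(0)=0$. The universal multiplier problem asks when
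\[
 \|m\|_{\cU}=\sup_{X,\cL}\|m(\cL)\|_{L^p(X)\to L^p(X)}
\]
is finite. Throughout, $1<p<\infty$, $p\ne2$, and $p'=p/(p-1)$. Put
\[
 \sigma_r=\arcsin|1-2/r|,\qquad \phi_r=\frac\pi2-\sigma_r,\qquad
 \Sigma_\theta=\{z\ne0:|\arg z|<\theta\},
\]
and write $\sigma=\sigma_p$, $\phi=\phi_p$.

The problem goes back to Stein \cite{Stein}, who treated multipliers of Laplace transform type. Cowling \cite{Cowling} showed that bounded holomorphy on a sector of angle greater than $\pi|1/p-1/2|$ suffices. Carbonaro--Dragi\v cevi\'c \cite{CD} reached the sector $\Sigma_\sigma$, provided that the boundary values of $m$ satisfy a scale-invariant $L^2$ Sobolev condition of order $s>3/2$. Haase--Pannasch \cite{HP}, following Kriegler--Weis \cite{KW}, lowered this to $s>1$. He \cite{He} recently determined the optimal angle on $L^p(X;\ell^q)$, with boundary order $s>3$. The results at the critical angle pass through norm estimates for imaginary powers, in the tradition of Meda \cite{Meda}.

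Necessary conditions have come mainly from the Ornstein--Uhlenbeck operator \cite{GCMST,HMM}. By the work of Hebisch--Mauceri--Meda \cite{HMM}, a universal multiplier extends to a bounded holomorphic function on $\Sigma_\sigma$. We therefore assume that $m\in H^\infty(\Sigma_\sigma)$. With the sector known, the remaining question is which condition the boundary values must satisfy.

We answer it in terms of one operator,
\[
 \cD=-\frac{d^2}{dx^2}-\frac d{dx}\qquad\text{on }L^2(\R,e^x\,dx).
\]
Its spectrum on $L^p$ is the parabola
\[
 P(\xi)=\Bigl(\frac1p-i\xi\Bigr)\Bigl(\frac1{p'}+i\xi\Bigr),\qquad \xi\in\R,
\]
which lies in $\Sigma_\sigma$ except for one point of tangency with each boundary ray. Write $M_p$ for the algebra of Fourier multipliers of $L^p(\R)$, and set
\[
 \|m\|_{\cP}=\sup_{t>0}\|m(tP(\cdot))\|_{M_p}.
\]
This is the supremum of the $L^p$ norms of the operators $m(t\cD)$; see Lemma~\ref{lem:drift}.

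A third norm is read off the boundary rays. The \emph{Mellin spectrum} of $m$ is the support of the Fourier transform of the bounded function $x\mapsto m(e^x)$. If it is compact, then $z\mapsto m(e^z)$ extends to an entire function. Fix a real $\eta\in C_c^\infty((-\frac12,\frac12))$ with $\eta=1$ on $[-\frac14,\frac14]$. For such $m$ and $N\ge1$, put
\[
 [m]_N=\max_{\pm}\ \sup_{a\in\R}\
 \bigl\|x\mapsto\eta(\sqrt N\,x)\,m(e^{a+x\pm i\sigma})\bigr\|_{M_p}.
\]
Finally, fix an even $\vartheta\in C_c^\infty((-4,4))$ with $\vartheta=1$ on $[-2,2]$. Define $k_j$ by $\widehat k_0=\vartheta$ and $\widehat k_j=\vartheta(2^{-j}\cdot)-\vartheta(2^{1-j}\cdot)$ for $j\ge1$, and let
\[
 m_j(\lambda)=\int_\R k_j(a)\,m(e^{-a}\lambda)\,da .
\]
Then $m=\sum_{j\ge0}m_j$, and for $j\ge1$ the Mellin spectrum of $m_j$ lies in $\{2^j\le|\tau|\le2^{j+2}\}$.

Unless stated otherwise, constants depend only on $p$ and on the fixed cutoffs.

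\begin{maintheorem}\label{thm:A}
Let $1<p<\infty$, $p\ne2$, and $m\in H^\infty(\Sigma_\sigma)$. If $N\ge1$ and the Mellin spectrum of $m$ lies in $\{N\le|\tau|\le4N\}$, then
\begin{equation}\label{eq:equivalence}
 \|m\|_{\cU}\simeq\|m\|_{\cP}\simeq[m]_N .
\end{equation}
For arbitrary $m$,
\begin{equation}\label{eq:sandwich}
 \sup_{j\ge0}\,[m_j]_{2^j}\lesssim\|m\|_{\cP}\le\|m\|_{\cU}
 \lesssim\sum_{j\ge0}[m_j]_{2^j},
\end{equation}
and
\begin{equation}\label{eq:dini}
 \|m\|_{\cU}\lesssim\|m\|_{\cP}
 +\int_0^1\|m(e^h\,\cdot)-m\|_{\cP}\,\frac{dh}h .
\end{equation}
\end{maintheorem}

Thus a question about all symmetric contraction semigroups is reduced, up to the Dini integral, to a question about Fourier multipliers on the line. Multiplier theorems on parabolic regions are familiar for particular operators, such as sub-Laplacians with drift \cite{HMM2}. On homogeneous trees, Celotto--Meda--Wr\'obel \cite{CMW} characterized the spherical multipliers by a Fourier multiplier condition on their boundary values. We know of no earlier result in which such a condition controls every generator.

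The intervals in $[m]_N$ have length $N^{-1/2}$, and not length one. So boundary values are tested less severely than Fourier multipliers are. Hirschman's critical H\"older exponent for Fourier multipliers is $|1/p-1/2|$ \cite{Hirschman}. Corollary~\ref{cor:regularity} shows that the critical H\"older exponent for universal multipliers is exactly half of it. More generally, if smoothness is measured in $L^v$, $2\le v\le\infty$, the critical order is
\[
 \max\Bigl\{\frac1v,\ \frac1{2v}+\frac12\Bigl|\frac1p-\frac12\Bigr|\Bigr\}.
\]
The case $v=2$ is the scale used in \cite{CD,HP,He}. Corollary~\ref{cor:holder} gives a necessary and sufficient condition for $t\mapsto m(t\cL)$ to be H\"older continuous in operator norm, uniformly in $\cL$. Corollary~\ref{cor:extremal} shows that $\cD$ can be replaced by the Ornstein--Uhlenbeck operator on the line, or by the family of all Euclidean Laplacians.

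We do not know whether the integral in \eqref{eq:dini} can be dropped, so the description of $\|m\|_{\cU}$ for general $m$ is not exact. If the Mellin spectrum lies in $[-N,N]$, the gap is at most a factor $\log(2+N)$. Bounded operators on $L^p$ extend boundedly to $L^p(\ell^q)$ for $q$ between $p$ and $2$ \cite{MZ}, so all our results hold on those spaces. The other pairs $(p,q)$ considered in \cite{He} are not treated here.

\medskip
\noindent\emph{Strategy of the proof.}
The difficult inequality is $\|m\|_{\cU}\lesssim[m]_N$. We cut a boundary ray into windows of relative length $N^{-1/2}$. One window is handled by transference along the contraction semigroup at the critical complex angle. The task is to add the windows without loss.

For this we prove that the windows decouple in $\ell^p$, even when $p<2$. The angle $\sigma_r$ has nonzero derivative at $r=p$. Changing the exponent by $N^{-1/2}$ therefore weights consecutive windows by a geometric progression, and real interpolation turns these weights into an $\ell^p$ sum. This covers a range of frequencies of ratio $N^{1/4}$.

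Widely separated ranges behave like martingale differences, and we split them in the manner of Davis \cite{Davis}. The large jumps are summable in $\ell^p$. After the semigroup has acted, the other part stays essentially on a set of controlled measure, where an $L^2$ estimate shows that it is negligible.

\medskip
\noindent\emph{Organization of the paper.}
Section~\ref{sec:preparation} collects known facts and proves the two decoupling statements, Propositions~\ref{prop:windows} and~\ref{prop:davis}. Section~\ref{sec:proof} proves Theorem~\ref{thm:A}, first the upper bound and then the lower bounds. Section~\ref{sec:applications} contains the applications.

\section{Preparation}\label{sec:preparation}

\subsection{Contractivity and transference}\label{subsec:classical}

Let $\cL$ be a symmetric contraction generator. We use two known theorems.

\begin{itemize}
\item \emph{Complex contractivity.} For $1<r<\infty$,
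\begin{equation}\label{eq:contractive}
 \|e^{-z\cL}\|_{L^r(X;\ell^2)\to L^r(X;\ell^2)}\le1,\qquad |\arg z|\le\phi_r .
\end{equation}
The scalar statement is due to Liskevich--Perelmuter \cite{LP} for submarkovian semigroups; see \cite[Corollary~6.1]{HaaseForms} for the general case. The $\ell^2$-valued statement follows from \cite{MZ}; see also \cite[Proposition~2.7]{He}.

\item \emph{Calculus on larger sectors.} By \cite[Theorem~1]{CD} with boundary order $2$, and Cauchy's estimates,
\begin{equation}\label{eq:crude}
 \|h(\cL)\|_{L^r\to L^r}\le C_r\,\varepsilon^{-2}\sup_{\Sigma_{\sigma_r+\varepsilon}}|h|,
 \qquad 0<\varepsilon\le1,
\end{equation}
for holomorphic $h$. Applying this to $\sum_b\pm h_b$ and using Khintchine's inequality gives
\begin{equation}\label{eq:square}
 \Bigl\|\Bigl(\sum_b|h_b(\cL)f|^2\Bigr)^{1/2}\Bigr\|_r
 \le C_r\,\varepsilon^{-2}\|f\|_r\sup_{\Sigma_{\sigma_r+\varepsilon}}\sum_b|h_b| .
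\end{equation}
\end{itemize}

The operator $\overline\cL f=\overline{\cL\bar f}$ is again a symmetric contraction generator, and
\begin{equation}\label{eq:adjoint}
 h(\cL)^*g=\overline{h(\overline\cL)\bar g}.
\end{equation}
Hence $\|m\|_{\cU}$ does not change if $p$ is replaced by $p'$, or if $m(\lambda)$ is replaced by $\overline{m(\bar\lambda)}$. The same is true of $\|m\|_{\cP}$ and $[m]_N$.

Replacing $X$ by $X\times(0,\infty)$ and $\cL$ by $\cL\otimes I$ does not change the norm of $m(\cL)$. In proving upper bounds we therefore assume that $\mu$ is nonatomic and infinite.

Put
\[
 A=e^{i\sigma}\cL .
\]
For $u\ge0$, the operator $e^{iuA}=e^{-ue^{-i\phi}\cL}$ is a contraction on $L^p$. The next lemma is a case of Haase's semigroup version \cite{HaaseTransference} of the Coifman--Weiss transference principle \cite{CW}.

\begin{lemma}\label{lem:transference}
Let $\kappa\in L^1(\R)$ be supported in $[a,b]\subset(0,\infty)$, and let $B(\zeta)=\int\kappa(u)e^{iu\zeta}\,du$. Then
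\[
 \|B(A)\|_{L^p\to L^p}\le(b/a)^{1/p}\,\|B|_\R\|_{M_p}.
\]
\end{lemma}

\begin{proof}
Let $F(v)=\one_{[0,b]}(v)e^{ivA}f$ and $G(s)=\int\kappa(u)F(u-s)\,du$. By Fubini's theorem, $\|G\|_{L^p(\R\times X)}\le\|B\|_{M_p}b^{1/p}\|f\|_p$. For $0\le s\le a$ we have $B(A)f=e^{isA}G(s)$, so $\|B(A)f\|_p\le\|G(s)\|_p$. Integrate the $p$-th power over $s\in[0,a]$.
\end{proof}

We also need to move Fourier multiplier norms between tangent curves. For an entire function $F$, a smooth curve $\gamma:(-1,1)\to\C$ and $N\ge1$, write
\[
 [F]_{\gamma,N}=\sup_{a\in\R}\|\eta(\sqrt N\,x)F(a+\gamma(x))\|_{M_p}.
\]

\begin{lemma}\label{lem:tangent}
Suppose that $\gamma_1(x)-\gamma_2(x)=O(x^2)$ as $x\to0$, and that $F(z)e^{-4N|\Ima z|}$ is bounded. Then $[F]_{\gamma_1,N}\le C[F]_{\gamma_2,N}$, where $C$ depends only on the curves.
\end{lemma}

\begin{proof}
On horizontal lines, $F'$ is the convolution of $F$ with a fixed kernel of $L^1$ norm $O(N)$. Hence $[F^{(l)}]_{\gamma_2,N}\le(CN)^l[F]_{\gamma_2,N}$.

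Choose $\widetilde\eta\in C_c^\infty((-1,1))$ equal to one on $[-\frac12,\frac12]$, and let $h(x)=\widetilde\eta(\sqrt N x)(\gamma_1(x)-\gamma_2(x))$. After dilation by $\sqrt N$, the function $h$ has fixed support and $C^2$ norm $O(1/N)$. So $\|h\|_{M_p}\le C/N$. By Taylor's formula,
\[
 \eta(\sqrt Nx)F(a+\gamma_1(x))
 =\sum_{l\ge0}\frac{h(x)^l}{l!}\,\eta(\sqrt Nx)F^{(l)}(a+\gamma_2(x)).
\]
Since $M_p$ is a Banach algebra, the sum has norm at most $e^{C^2}[F]_{\gamma_2,N}$.
\end{proof}

\subsection{Decomposition into levels}\label{subsec:levels}

Given a small $\varepsilon>0$, define exponents $p_l$ by
\[
 \frac1{p_l}=\frac1p+l\varepsilon,\qquad l\in\{-2,-1,0,1,2\}.
\]
We need real interpolation between these exponents, with constants independent of $\varepsilon$. The argument is the standard one; compare \cite[Chapter~5]{BL}.

Let $f\in L^p(X)$ and $0<\varepsilon\le1$. Choose increasing sets $E_J$, $J\in\Z$, with $\mu(E_J)=e^{J/\varepsilon}$, such that the values of $|f|$ on $E_J$ are at least its values off $E_J$. Put
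\[
 f_J=f\one_{E_J\setminus E_{J-1}},\qquad c_J=\max\{\|f_J\|_p,\|f_{J-1}\|_p\}.
\]
Then $f=\sum_Jf_J$ and $\sum_Jc_J^p\le2\|f\|_p^p$. Comparing $f_J$ with $f_{J-1}$ gives
\begin{equation}\label{eq:atoms}
 \mu\{f_J\ne0\}\le e^{J/\varepsilon},\qquad
 \|f_J\|_\infty\le c_J\bigl(2e^{-(J-1)/\varepsilon}\bigr)^{1/p}.
\end{equation}

\begin{lemma}\label{lem:levels}
Let $0<4\varepsilon\le\min\{1/p,1/p'\}$.
\begin{enumerate}
\item[(a)] $\|f_J\|_{p_l}\lesssim e^{lJ}c_J$ for $|l|\le2$.
\item[(b)] Let $u_J\ge0$ be functions on a $\sigma$-finite measure space with $\|u_J\|_{p_{\pm1}}\le e^{\pm J}d_J$. Then $\|\sum_Ju_J\|_p\lesssim\|d\|_{\ell^p}$.
\item[(c)] If $\varepsilon=1/K$ for an integer $K$, and instead $\|u_J\|_{p_{\pm1}}\le e^{\pm\varepsilon J}d_J$, then $\|\sum_Ju_J\|_p\lesssim K\|d\|_{\ell^p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $l\ge0$, part (a) is H\"older's inequality. For $l<0$, use \eqref{eq:atoms} and
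\[
 \|f_J\|_{p_l}\le\|f_J\|_p^{1-p|l|\varepsilon}\|f_J\|_\infty^{p|l|\varepsilon}.
\]
In (b) we may enlarge the space so that it is nonatomic and infinite. Let $\|g\|_{p'}=1$. By (a) at the exponent $p'$, we have $g=\sum_Ig_I$ with $\|g_I\|_{(p_{\pm1})'}\lesssim e^{\mp I}c'_I$ and $\|c'\|_{\ell^{p'}}\lesssim1$. Choosing the better sign gives $\int u_J|g_I|\lesssim e^{-|I-J|}d_Jc'_I$. Now sum over $I$ and $J$. For (c), apply (b) to each residue class of $J$ modulo $K$.
\end{proof}

\subsection{Decoupling of boundary windows}\label{subsec:windows}

For an integer $n\ge1$ and $y\in\R$, let
\[
 \rho_y(\zeta)=(1+iy-i\zeta)^{-n}.
\]
For real $\zeta$ we have $|\rho_y(\zeta)|=(1+(\zeta-y)^2)^{-n/2}$. Thus $\rho_y$ is a window of width $n^{-1/2}$ centred at $y$.

\begin{proposition}\label{prop:windows}
Let $1<p<\infty$, $p\ne2$, and let $n$ be sufficiently large. Let $Y\subset[0,3]$ be a set whose points are at mutual distance at least $1/(20\sqrt n)$. Then
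\[
 \sum_{y\in Y}\|\rho_y(A)f\|_p^p\lesssim\|f\|_p^p .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Pointwise majorants.}
Let $\varepsilon=n^{-1/2}$. Let $\beta\ne0$ be the derivative of $\sigma_r$ with respect to $1/r$ at $r=p$. Then
\[
 \theta_l:=\sigma_{p_l}-\sigma=l\beta\varepsilon+O(\varepsilon^2),\qquad |l|\le2 .
\]
By \eqref{eq:contractive}, $S_l(u)=\exp(iue^{i\theta_l}A)$ is a contraction on $L^{p_l}$ for $u\ge0$. Let $g$ be bounded, with support of finite measure. The gamma integral and the spectral theorem give
\[
 \rho_y(A)g=\frac{e^{in\theta_l}}{\Gamma(n)}\int_0^\infty
 u^{n-1}\exp\bigl(-(1+iy)e^{i\theta_l}u\bigr)S_l(u)g\,du .
\]
Put $s_y=\beta\sqrt n\,y$. The real part of the exponent is
\[
 -u\cos\theta_l+uy\sin\theta_l\le-u+ls_y+C+C\frac{|u-n|}{\sqrt n}.
\]
Consequently, for all $y\in Y$ and $|l|\le2$,
\begin{equation}\label{eq:majorant}
 |\rho_y(A)g|\lesssim e^{ls_y}W_l,\qquad
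 W_l=\int_0^\infty\frac{u^{n-1}e^{-u}}{\Gamma(n)}\,e^{C|u-n|/\sqrt n}\,|S_l(u)g|\,du .
\end{equation}
The function $W_l$ does not depend on $y$. The integral of $e^{\pm C(u-n)/\sqrt n}$ against the gamma density equals $e^{\mp C\sqrt n}(1\mp C/\sqrt n)^{-n}$, which is bounded for large $n$. Hence $\|W_l\|_{p_l}\lesssim\|g\|_{p_l}$.

\medskip
\noindent\emph{Step 2. Summation over the windows.}
Let $l=\pm1$. By \eqref{eq:majorant} with $l+1$ and $l-1$,
\[
 e^{-ls_y}|\rho_y(A)g|\lesssim\min\{e^{s_y}W_{l+1},\,e^{-s_y}W_{l-1}\}.
\]
The numbers $s_y$ are separated by at least $|\beta|/20$. Summing two geometric series, we get
\[
 \sum_{y\in Y}\bigl(e^{-ls_y}|\rho_y(A)g|\bigr)^{p_l}\lesssim(W_{l+1}W_{l-1})^{p_l/2}.
\]
Equip $X\times Y$ with the measure that equals $e^{-s_y/\varepsilon}\mu$ on $X\times\{y\}$, and define
\[
 Vg(x,y)=e^{s_y/(p\varepsilon)}\rho_y(A)g(x).
\]
For $l=-1,0,1$ we have
\begin{equation}\label{eq:density}
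 \|Vg\|_{p_l}^{p_l}=\sum_{y\in Y}\|e^{-ls_y}\rho_y(A)g\|_{p_l}^{p_l}.
\end{equation}
H\"older's inequality therefore yields
\[
 \|Vg\|_{p_l}\lesssim\|g\|_{p_{l+1}}^{1/2}\|g\|_{p_{l-1}}^{1/2},\qquad l=\pm1 .
\]
Take $g=f_J$. By Lemma~\ref{lem:levels}(a), $\|Vf_J\|_{p_{\pm1}}\lesssim e^{\pm J}c_J$. Lemma~\ref{lem:levels}(b) gives $\|Vf\|_p\lesssim\|f\|_p$. By \eqref{eq:density} with $l=0$, this is the assertion.
\end{proof}

\subsection{A Davis decomposition}\label{subsec:davis}

For large $N$, an integer $\nu\ge8$ and $b\in\Z$, put
\begin{equation}\label{eq:parameters}
 \begin{gathered}
 n=\lfloor N/100\rfloor,\qquad Q=N^{1/4},\\
 \varphi_b(\lambda)=\bigl(e^{-Q^{-b}\lambda}-e^{-Q^{1-b}\lambda}\bigr)^\nu,\qquad
 T_b(\lambda)=\exp\bigl(-(1+ne^{-i\phi})Q^{-b}\lambda\bigr).
 \end{gathered}
\end{equation}
On $\Sigma_\theta$, $\theta<\pi/2$, we have $|e^{-z}-e^{-Qz}|\le(e^{-c|z|}-e^{-cQ|z|})/c$ with $c=\cos\theta$. Hence, on such a sector,
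\begin{equation}\label{eq:plateau}
 \sum_b|\varphi_b(\lambda)|\le C_{\theta,\nu},\qquad
 |\varphi_b(\lambda)|\le C_{\theta,\nu}\,e^{-cQ^{-b}|\lambda|}.
\end{equation}
For $\lambda>0$ we have the much smaller bound
\begin{equation}\label{eq:real-axis}
 |T_b(\lambda)\varphi_b(\lambda)|\le\sup_{x>0}\,(Qx)^\nu e^{-nx\cos\phi}
 \le C_\nu N^{-3\nu/4}.
\end{equation}

\begin{proposition}\label{prop:davis}
Let $1<p<2$. There is an integer $\nu=\nu(p)\ge8$ such that the following holds for all sufficiently large $N$. For $f\in L^p(X)$, and $b$ ranging over a finite subset of $\Z$, one can write $(T_b\varphi_b^2)(\cL)f=a_b+e_b$ with
\[
 \Bigl(\sum_b\|a_b\|_p^p\Bigr)^{1/p}\lesssim\|f\|_p,\qquad
 \Bigl\|\Bigl(\sum_b|e_b|^2\Bigr)^{1/2}\Bigr\|_p\lesssim N^{-3}\|f\|_p .
\]
\end{proposition}

\begin{proof}
Implicit constants may depend on $\nu$, which is chosen in Step~3. By splitting the index set into $\nu$ parts, we may assume that all indices $b$ are congruent modulo $\nu$.

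By the binomial formula, $T_b\varphi_b$ is a linear combination, with coefficients depending only on $\nu$, of the functions
\begin{equation}\label{eq:exponentials}
 e^{-zQ^{-b}\lambda},\qquad z=ne^{-i\phi}+1+(\nu-l)+lQ,\quad 0\le l\le\nu .
\end{equation}
These $z$ satisfy $|z|\lesssim N$ and $|\arg z|\le\phi-c/N$. So there is an integer $K\simeq N$ such that \eqref{eq:contractive} applies to them whenever $|1/r-1/p|\le1/K$. Fix $r_0\in(1,p)$ depending only on $p$. For large $N$, these exponents $r$ lie in a fixed compact subset of $(r_0,2)$. In Steps~1--3, $r$ is any one of them.

\medskip
\noindent\emph{Step 1. Splitting an atom.}
Let $|g|\le1$ and $\mu\{g\ne0\}\le1$. Put
\[
 g_b=\varphi_b(\cL)g,\qquad S=\Bigl(\sum_b|g_b|^2\Bigr)^{1/2},\qquad
 s_b=\Bigl(\sum_{b'<b}|g_{b'}|^2\Bigr)^{1/2},\qquad
 s_b^+=(s_b^2+|g_b|^2)^{1/2}.
\]
By \eqref{eq:square} and \eqref{eq:plateau}, $\|S\|_v\lesssim1$ for $r_0\le v\le2$. Define
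\[
 \alpha_b=g_b\one_{\{|g_b|>s_b\}},\qquad \beta_b=g_b-\alpha_b .
\]
Comparison with the integral of $x^{v/2-1}$ over $(0,S^2)$ shows that
\begin{equation}\label{eq:partial-sums}
 \sum_b|g_b|^2(s_b^+)^{v-2}\le\frac2v\,S^v,\qquad 0<v\le2 .
\end{equation}
Here and below, terms with vanishing numerator are omitted. Where $\alpha_b\ne0$ we have $s_b^+\ge\sqrt2\,s_b$, and where $\beta_b\ne0$ we have $s_b^+\le\sqrt2\,s_b$. Hence, pointwise,
\begin{equation}\label{eq:davis}
 \sum_b|\alpha_b|^p\lesssim S^p,\qquad \sum_b|\beta_b|^2s_b^{r-2}\lesssim S^r .
\end{equation}
Our aim is to prove
\begin{equation}\label{eq:negligible}
 \bigl\|\bigl((T_b\varphi_b)(\cL)\beta_b\bigr)_b\bigr\|_{L^r(\ell^2)}\lesssim N^{-4}.
\end{equation}

\medskip
\noindent\emph{Step 2. A weighted estimate from contractivity.}
Fix one $z$ from \eqref{eq:exponentials}. Write $U_b=e^{-zQ^{-b}\cL}$ and $t=(NQ^{-\nu})^{1/2}$, so that $t\le N^{-\nu/16}$. For $d\ge\nu$, let
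\[
 E_d=\Bigl(\sum_b|(I-U_{b+d})g_b|^2\Bigr)^{1/2},\qquad E=\sum_{d\ge\nu}E_d .
\]
On a fixed sector $\Sigma_\theta$ with $\sigma_{r_0}<\theta<\pi/2$, the second bound in \eqref{eq:plateau} gives, for large $N$,
\[
 \bigl|(1-e^{-zQ^{-b-d}\lambda})\varphi_b(\lambda)\bigr|
 \lesssim NQ^{-d}\cdot Q^{-b}|\lambda|\,e^{-cQ^{-b}|\lambda|/2}.
\]
So \eqref{eq:square} yields $\|E\|_v\lesssim t^2$ for $r_0\le v\le2$.

Let $h_b=(g_{b'})_{b'<b}$, an $\ell^2$-valued function. Then $|h_b|=s_b$ and $|U_bh_b|\le S+E$. We show that $h_b$ loses very little norm under $U_b$. By convexity,
\[
 \ell_b:=\|h_b\|_r^r-\|U_bh_b\|_r^r
 \le r\int_X s_b^{r-2}\sum_{b'<b}|g_{b'}|\,|(I-U_b)g_{b'}|\,d\mu .
\]
Sum over $b$ and write $b=b'+d$. Use $s_b\ge s_{b'}^+$, the Cauchy--Schwarz inequality in $b'$, and \eqref{eq:partial-sums} with $v=2r-2$. This gives
\begin{equation}\label{eq:loss}
 \sum_b\ell_b\lesssim\int_X ES^{r-1}\,d\mu\lesssim t^2 .
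\end{equation}

Now apply \eqref{eq:contractive} to the vector $(t\beta_b,h_b)$, and write $O_b=U_b\beta_b$. Since $x\mapsto x^{r/2}$ is concave,
\begin{align*}
 \int_X\Bigl[\bigl(t^2|O_b|^2+|U_bh_b|^2\bigr)^{r/2}-|U_bh_b|^r\Bigr]d\mu
 &\le\int_X\Bigl[\bigl(t^2|\beta_b|^2+s_b^2\bigr)^{r/2}-s_b^r\Bigr]d\mu+\ell_b\\
 &\le t^2\int_X|\beta_b|^2s_b^{r-2}\,d\mu+\ell_b .
\end{align*}
Let $R$ be the sum of $S$ and the functions $E$ belonging to the $\nu+1$ values of $z$. Then $\|R\|_v\lesssim1$ for $r_0\le v\le2$. By concavity again, the integrand on the left decreases if $|U_bh_b|$ is replaced by $R$. Together with \eqref{eq:davis} and \eqref{eq:loss}, this shows that
\[
 \sum_b\int_X\min\{t^r|O_b|^r,\ t^2|O_b|^2R^{r-2}\}\,d\mu\lesssim t^2 .
\]
Thus, with $O_b'=O_b\one_{\{t|O_b|>R\}}$ and $O_b''=O_b-O_b'$,
\begin{equation}\label{eq:weighted}
 \sum_b\|O_b'\|_r^r\lesssim t^{2-r},\qquad
 \int_X\sum_b|O_b''|^2R^{r-2}\,d\mu\lesssim1 .
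\end{equation}

\medskip
\noindent\emph{Step 3. Proof of \eqref{eq:negligible}.}
Let $\delta=N^{-\nu/4}$ and $\Omega=\{R\le\delta\}$. Then $\int_\Omega R^r\,d\mu\lesssim\delta^{r-r_0}$. By \eqref{eq:weighted}, the inclusion $\ell^r\subset\ell^2$ and H\"older's inequality,
\[
 \|\one_\Omega(O_b)_b\|_{L^r(\ell^2)}
 \lesssim t^{2/r-1}+\delta^{(r-r_0)(1/r-1/2)} .
\]
Summing over the values of $z$ gives the same bound for $\one_\Omega((T_b\varphi_b)(\cL)\beta_b)_b$.

The complement of $\Omega$ has measure $O(\delta^{-2})$. By H\"older's inequality, the spectral theorem and \eqref{eq:real-axis},
\[
 \bigl\|\one_{X\setminus\Omega}\bigl((T_b\varphi_b)(\cL)\beta_b\bigr)_b\bigr\|_{L^r(\ell^2)}
 \lesssim\delta^{-1}N^{-3\nu/4}\|S\|_2\lesssim N^{-\nu/2}.
\]
The left side of \eqref{eq:negligible} is therefore $O(N^{-c_0\nu})$, where $c_0>0$ depends only on $p$. Choose $\nu\ge\max\{8,4/c_0\}$.

\medskip
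\noindent\emph{Step 4. Summing the atoms.}
Decompose $f=\sum_Jf_J$ as in \eqref{eq:atoms}, with $\varepsilon=1$. Then $f_J$ is $Cc_Je^{-J/p}$ times a function $g$ as in Step~1, for the measure $e^{-J}\mu$. So $\varphi_b(\cL)f_J=\alpha_{b,J}+\beta_{b,J}$, where
\begin{align*}
 \|(\alpha_{b,J})_b\|_{L^v(\ell^p)}&\lesssim c_Je^{J(1/v-1/p)},&& r_0\le v\le2,\\
 \bigl\|\bigl((T_b\varphi_b)(\cL)\beta_{b,J}\bigr)_b\bigr\|_{L^r(\ell^2)}
 &\lesssim N^{-4}c_Je^{J(1/r-1/p)},&& 1/r=1/p\pm1/K .
\end{align*}
Put
\[
 a_b=(T_b\varphi_b)(\cL)\sum_J\alpha_{b,J},\qquad
 e_b=\sum_J(T_b\varphi_b)(\cL)\beta_{b,J}.
\]
The operators $(T_b\varphi_b)(\cL)$ have norm at most $2^\nu$ on $L^p$. The bound for $a_b$ follows from Lemma~\ref{lem:levels}(c) with a fixed large integer. The bound for $e_b$ follows from the same lemma with the integer $K\simeq N$.
\end{proof}

\section{The universal multiplier theorem}\label{sec:proof}

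\subsection{The upper bound}\label{subsec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:A}: the inequality $\|m\|_{\cU}\lesssim{[m]_N}$]
Let the Mellin spectrum of $m$ lie in $\{N\le|\tau|\le4N\}$. The positive and negative frequencies of $m(e^x)$ can be separated by convolution with kernels of $L^1$ norm $O(1)$. This increases $[m]_N$ by at most a constant factor. By the symmetries noted after \eqref{eq:adjoint}, we may assume that $p<2$, that the Mellin spectrum lies in $[N,4N]$, and that $[m]_N\le1$.

We use the variable $\zeta=e^{i\sigma}\lambda$ and put $M(\zeta)=m(\lambda)$. Then $m(\cL)=M(A)$, and $\Sigma_\sigma$ becomes $\{0<\arg\zeta<2\sigma\}$. Since the $M_p$ norm dominates the supremum norm, $|M|\le1$ on $(0,\infty)$. The Paley--Wiener theorem gives
\begin{equation}\label{eq:M-size}
 |M(\zeta)|\le\max\{e^{-N\arg\zeta},\,e^{-4N\arg\zeta}\}.
\end{equation}
For bounded $N$ the result now follows from \eqref{eq:crude}, so let $N$ be large. Lemma~\ref{lem:tangent}, applied to the curves $\log(1+x)-i\sigma$ and $x-i\sigma$, gives
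\begin{equation}\label{eq:M-local}
 \sup_{t>0}\|\eta(\sqrt Nx)M(t(1+x))\|_{M_p}\lesssim1 .
\end{equation}
We use the notation \eqref{eq:parameters}, with $\nu$ from Proposition~\ref{prop:davis}. The windows $\rho_y$ are formed with the same $n$.

\medskip
\noindent\emph{Step 1. Factorization on a window.}
Choose $\chi\in C_c^\infty((-1,1))$ with $\sum_{w\in\Z}\chi(\cdot-w)=1$. Let $\chi_w(\zeta)=\chi(\sqrt N\log\zeta-w)$ for $\zeta>0$. To each $w\in\Z$ attach integers $k=k(w)$, $b=b(w)$ and a number $y_w\in[1,2)$ by
\[
 e^{w/\sqrt N}=2^ky_w,\qquad Q^{b-1}<2^k\le Q^b .
\]
Put $\theta_w=2^kQ^{-b}\in(1/Q,1]$, and let $y_w'$ be a point of $n^{-1/2}\Z$ nearest to $\theta_wy_w$. With $\psi(\lambda)=\lambda e^{-\lambda}$, define
\[
 G_w(\zeta)=\psi(2^{-k}\lambda)\,\rho_{y_w}(2^{-k}\zeta)^2\,
 \rho_{y_w'}(Q^{-b}\zeta)\,T_b(\lambda)\varphi_b(\lambda)^2 .
\]

Let $\zeta=2^kx$, with $x$ in the complex disc $|x-y_w|\le4N^{-1/2}$. There $|\psi(2^{-k}\lambda)|\simeq|\varphi_b(\lambda)|\simeq1$. Moreover,
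\[
 \rho_y(x)=e^{in(x-y)+O(n|x-y|^2)}\quad\text{for }|x-y|\le\tfrac12,\qquad
 T_b(\lambda)=e^{in\theta_wx}e^{-Q^{-b}\lambda}.
\]
Put $u_w=2n+2n\theta_w\in[0,N/25]$. It follows that $e^{-iu_wx}G_w(2^kx)$ is holomorphic and of modulus $\simeq1$ on the disc. By Cauchy's estimates, the function
\[
 \omega_w(x)=\frac{\chi_w(2^kx)\,e^{iu_wx}}{G_w(2^kx)},
\]
extended by zero to $\R$, satisfies
\begin{equation}\label{eq:bump}
 \supp\omega_w\subset\{|x-y_w|\le3N^{-1/2}\},\qquad |\omega_w^{(l)}|\le C_lN^{l/2}.
\end{equation}
Let $\widetilde B_w(x)=M(2^kx)e^{-iu_wx}\omega_w(x)$. By construction,
\begin{equation}\label{eq:factor}
 M(\zeta)=\sum_wG_w(\zeta)\widetilde B_w(2^{-k}\zeta),\qquad \zeta>0 .
\end{equation}
Split $\omega_w$ into a bounded number of similar bumps, each supported where some $\eta(\sqrt N(x/x_0-1))$ equals one. Each bump has $M_p$ norm $O(1)$. So \eqref{eq:M-local} gives $\|\widetilde B_w\|_{M_p}\lesssim1$.

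\medskip
\noindent\emph{Step 2. Holomorphic approximation of $\widetilde B_w$.}
Write $\widetilde B_w(x)=\int\kappa_w(u)e^{iux}\,du$. We claim that, for every $l$,
\begin{equation}\label{eq:tails}
 |\kappa_w(u)|\le C_l(N+|u|)^{-l},\qquad u\notin[N/4,5N].
\end{equation}
Fix a Schwartz function $q$ that does not vanish on $[-1,1]$ and whose Fourier transform is supported in $[-1,1]$. The function $s\mapsto M(2^ke^s)q(s)$ has $L^1$ norm $O(1)$ and spectrum in $[N-1,4N+1]$. Hence, on the support of $\omega_w$,
\[
 M(2^kx)=\frac1{q(\log x)}\int_{N-1}^{4N+1}c(\tau)x^{i\tau}\,d\tau,\qquad |c(\tau)|\lesssim1 .
\]
Thus $\kappa_w(u)$ is a superposition of oscillatory integrals with phase $\tau\log x-(u+u_w)x$ and with amplitude satisfying \eqref{eq:bump}. On the support, $\tau/x-u_w\in[0.4N,4.1N]$. For $u\notin[N/4,5N]$, the first derivative of the phase has modulus $\gtrsim N+|u|$, and the higher derivatives are $O(N)$. Each integration by parts gains a factor $N^{1/2}/(N+|u|)$. This proves \eqref{eq:tails}.

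Choose $\vartheta_1\in C_c^\infty((1/8,6))$ equal to one on $[1/4,5]$, and define
\[
 B_w(\zeta)=\int\kappa_w(u)\vartheta_1(u/N)e^{iu\zeta}\,du .
\]
On $\R$, this is the convolution of $\widetilde B_w$ with a kernel of $L^1$ norm $O(1)$. So $\|B_w\|_{M_p}\lesssim1$. By \eqref{eq:tails} and the Paley--Wiener theorem,
\begin{equation}\label{eq:B-size}
 \|B_w-\widetilde B_w\|_{L^\infty(\R)}\lesssim N^{-5},\qquad
 |B_w(\zeta)|\lesssim\max\{1,e^{-6N\Ima\zeta}\}.
\end{equation}
Lemma~\ref{lem:transference}, applied to the generator $2^{-k}\cL$, gives
\begin{equation}\label{eq:B-operator}
 \|B_w(2^{-k}A)\|_{L^p\to L^p}\lesssim1 .
\end{equation}

\medskip
\noindent\emph{Step 3. The approximation error.}
Put
\[
 H_b(\zeta)=\sum_{w:\,b(w)=b}\psi(2^{-k}\lambda)\,\rho_{y_w}(2^{-k}\zeta)^2\,
 \rho_{y_w'}(Q^{-b}\zeta)\,B_w(2^{-k}\zeta)
\]
and
\[
 \mathcal E(\zeta)=M(\zeta)-\sum_bH_b(\zeta)T_b(\lambda)\varphi_b(\lambda)^2 .
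\]
For a small fixed $c>0$, consider the sector $\mathcal S_c=\{-c/N\le\arg\zeta\le2\sigma+c/N\}$. On it, $|T_b|\le1$ and $|\varphi_b|\lesssim1$. For $y\in[0,3]$, the distance from $y-i$ to $\mathcal S_c$ is at least $1-O(1/N)$, so $|\rho_y|\lesssim1$ there. By \eqref{eq:B-size}, $|B_w(2^{-k}\zeta)|\lesssim\exp(6c\,2^{-k}|\zeta|)$. For small $c$, this growth is absorbed by the exponential decay of $\psi(2^{-k}\lambda)$. Each $k$ corresponds to $O(\sqrt N)$ indices $w$. Therefore
\begin{equation}\label{eq:H-size}
 \sum_b|H_b|\lesssim N^{1/2},\qquad |\mathcal E|\lesssim N^{1/2}\qquad\text{on }\mathcal S_c .
\end{equation}

On the ray $\zeta>0$, \eqref{eq:factor} and \eqref{eq:B-size} give $|\mathcal E|\lesssim N^{-9/2}$. On the ray $\arg\zeta=2\sigma$, the function $M$ is exponentially small in $N$ by \eqref{eq:M-size}. So is $\rho_{y_w}$, because the segment $[1,2]-i$ has distance greater than one from that ray. Hence $|\mathcal E|\lesssim N^{-9/2}$ on both rays, and between them by the Phragm\'en--Lindel\"of principle. The three-lines theorem in the variable $\log\zeta$ now gives $|\mathcal E|\lesssim N^{-2}$ on $\mathcal S_{c/2}$. By \eqref{eq:crude},
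\[
 \|\mathcal E(A)\|_{L^p\to L^p}\lesssim1 .
\]

\medskip
\noindent\emph{Step 4. The main term.}
The series over $b$ converges pointwise and boundedly on the spectrum. It therefore suffices to bound its finite partial sums uniformly. Let $f\in L^p$ and $g\in L^{p'}$ have norm one, and write $(T_b\varphi_b^2)(\cL)f=a_b+e_b$ as in Proposition~\ref{prop:davis}.

By \eqref{eq:square}, \eqref{eq:adjoint} and \eqref{eq:H-size},
\[
 \Bigl|\sum_b\langle H_b(A)e_b,g\rangle\Bigr|
 \le\|(e_b)_b\|_{L^p(\ell^2)}\,\|(H_b(A)^*g)_b\|_{L^{p'}(\ell^2)}
 \lesssim N^{-3}N^{5/2}\le1 .
\]
For the other part, put
\[
 f_w=\rho_{y_w}(2^{-k}A)\,\rho_{y_w'}(Q^{-b}A)\,a_b,\qquad
 g_w=\rho_{y_w}(2^{-k}A)^*\,\psi(2^{-k}\cL)g .
\]
By \eqref{eq:B-operator},
\begin{equation}\label{eq:main-term}
 \Bigl|\sum_b\langle H_b(A)a_b,g\rangle\Bigr|
 =\Bigl|\sum_w\langle B_w(2^{-k}A)f_w,g_w\rangle\Bigr|
 \lesssim\Bigl(\sum_w\|f_w\|_p^p\Bigr)^{\frac1p}\Bigl(\sum_w\|g_w\|_{p'}^{p'}\Bigr)^{\frac1{p'}}.
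\end{equation}

For fixed $k$, the points $y_w$ are separated by at least $N^{-1/2}\ge1/(20\sqrt n)$. Apply Proposition~\ref{prop:windows} to $2^{-k}\overline\cL$ at the exponent $p'$. Since $p'>2$, estimate \eqref{eq:square} then gives
\[
 \sum_w\|g_w\|_{p'}^{p'}\lesssim\sum_k\|\psi(2^{-k}\cL)g\|_{p'}^{p'}
 \le\bigl\|(\psi(2^{-k}\cL)g)_k\bigr\|_{L^{p'}(\ell^2)}^{p'}\lesssim1 .
\]

For $f_w$ we use Proposition~\ref{prop:windows} twice. Fix $b$ and $y'\in n^{-1/2}\Z\cap[0,3]$. If $b(w)=b$ and $y_w'=y'$, then $\theta_wy_w$ lies within $n^{-1/2}$ of $y'$ and exceeds $N^{-1/4}$. So $k(w)$ takes at most two values. Apply the proposition first to the generators $2^{-k}\cL$, and then to $Q^{-b}\cL$. We obtain
\[
 \sum_w\|f_w\|_p^p\lesssim\sum_b\sum_{y'}\|\rho_{y'}(Q^{-b}A)a_b\|_p^p
 \lesssim\sum_b\|a_b\|_p^p\lesssim1 .
\]
Thus \eqref{eq:main-term} is $O(1)$. Together with Step~3, this proves $\|m(\cL)\|_{L^p\to L^p}\lesssim1$.
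\end{proof}

\subsection{Necessity of the conditions}\label{subsec:lower}

The operator $\cD$ is associated with the Dirichlet form $\int_\R|f'|^2e^x\,dx$, so it is a symmetric contraction generator. The following computation is standard.

\begin{lemma}\label{lem:drift}
For $m\in H^\infty(\Sigma_\sigma)$ and $t>0$, the norm of $m(t\cD)$ on $L^p(\R,e^x\,dx)$ equals $\|m(tP(\cdot))\|_{M_p}$. In particular, $\|m\|_{\cP}\le\|m\|_{\cU}$.
\end{lemma}

\begin{proof}
Multiplication by $e^{x/2}$ conjugates $\cD$ to $-d^2/dx^2+1/4$ on $L^2(\R)$. For $f\in C_c^\infty(\R)$, let $\widetilde f(a)=\int f(x)e^{ax}\,dx$. Then
\[
 m(t\cD)f(x)=\frac1{2\pi i}\int_{\Rea a=1/2}m(ta(1-a))\,\widetilde f(a)\,e^{-ax}\,da .
\]
For $\Rea a=1/r$, the point $a(1-a)$ has argument at most $\sigma_r$ in modulus. By Cauchy's theorem and dominated convergence, the contour can be moved to the line $a=1/p-i\xi$, where $a(1-a)=P(\xi)$. So the isometry $f\mapsto e^{x/p}f$ onto $L^p(\R)$ conjugates $m(t\cD)$ to the Fourier multiplier $m(tP(\xi))$.
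\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:A}]
Let $\xi_0=\pm(pp')^{-1/2}$. The two points $P(\xi_0)$ lie on the two boundary rays, and
\[
 P(\xi_0(1+x))=(1+x)P(\xi_0)+\xi_0^2x^2 .
\]
Hence the two curves $\log P(\xi_0(1+x))-\log|P(\xi_0)|$ agree with the curves $x\pm i\sigma$ up to $O(x^2)$. By Lemma~\ref{lem:tangent},
\begin{equation}\label{eq:local-lower}
 [m]_N\lesssim\|m\|_{\cP}\qquad\text{if the Mellin spectrum of $m$ lies in }[-4N,4N].
\end{equation}
Together with Lemma~\ref{lem:drift} and the upper bound, this proves \eqref{eq:equivalence}.

Now let $m$ be arbitrary. The norm $\|\cdot\|_{\cP}$ is dilation invariant and $\|k_j\|_1\lesssim1$. So $\|m_j\|_{\cP}\lesssim\|m\|_{\cP}$, and \eqref{eq:local-lower} gives the first inequality in \eqref{eq:sandwich}.

We have $\|m_j\|_{\cU}\lesssim[m_j]_{2^j}$ for all $j\ge0$. For $j=0$ this follows from the Paley--Wiener theorem and \eqref{eq:crude}. The partial sums of $\sum_jm_j$ converge to $m$ pointwise and boundedly on $(0,\infty)$. The corresponding operators therefore converge strongly on $L^2$, and Fatou's lemma gives the last inequality in \eqref{eq:sandwich}.

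Finally, $\int k_j=0$ for $j\ge1$. Hence
\[
 \sum_{j\ge1}\|m_j\|_{\cP}\le\int_\R\sum_{j\ge1}|k_j(a)|\,\|m(e^{|a|}\,\cdot)-m\|_{\cP}\,da .
\]
Since $\sum_{j\ge1}|k_j(a)|\lesssim\min\{|a|^{-1},a^{-2}\}$, estimate \eqref{eq:dini} follows from \eqref{eq:sandwich} and \eqref{eq:local-lower}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The critical boundary regularity}\label{subsec:regularity}

For $s>0$ and $2\le v\le\infty$, define
\[
 \cH^{s,v}(m)=\|m\|_{H^\infty(\Sigma_\sigma)}
 +\max_\pm\sup_{a\in\R}\|\eta(x)\,m(e^{a+x\pm i\sigma})\|_{B^s_{v,\infty}(\R)},
\]
using nontangential boundary values. For $v=\infty$ and $s<1$, finiteness of this norm is a scale-invariant H\"older condition. For $v=2$, it is implied by the Sobolev condition of order $s$ used in \cite{CD,HP,He}.

\begin{corollary}\label{cor:regularity}
Let $2\le v\le\infty$ and
\[
 s_p(v)=\max\Bigl\{\frac1v,\ \frac1{2v}+\frac12\Bigl|\frac1p-\frac12\Bigr|\Bigr\}.
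\]
The inequality $\|m\|_{\cU}\le C_{p,s,v}\,\cH^{s,v}(m)$ holds if $s>s_p(v)$ and fails if $0<s<s_p(v)$.
\end{corollary}

\begin{proof}
We may assume that $p<2$. Put $\delta=\max\{1/v,\,1/p-1/2\}$, so that $2s_p(v)=\delta+1/v$. The classical embedding $B^\delta_{1/\delta,1}(\R)\subset M_p$ follows by interpolation between $B^{1/2}_{2,1}\subset M_1$ and $B^0_{\infty,1}\subset M_2$. For $h$ supported in $[-1,1]$, it gives
\[
 \|h\|_{M_p}\lesssim\|h\|_v^{1-\delta}\bigl(\|h\|_v+\|h'\|_v\bigr)^\delta .
\]
Let $\cH^{s,v}(m)\le1$ and $R=2^{j/2}$. On every unit interval, the function $x\mapsto m_j(e^{x\pm i\sigma})$ and its derivative have $L^v$ norms $O(2^{-js})$ and $O(2^{j-js})$, respectively. So $h(y)=\eta(y)m_j(e^{a+y/R\pm i\sigma})$ satisfies
\[
 \|h\|_v\lesssim R^{1/v-2s},\qquad\|h'\|_v\lesssim R^{1+1/v-2s}.
\]
Hence $[m_j]_{2^j}\lesssim2^{j(s_p(v)-s)}$. For $s>s_p(v)$, apply \eqref{eq:sandwich}.

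For the converse, fix a nonzero $\vartheta_2\in C_c^\infty((1,2))$. For large $R$, let
\[
 h_R(y)=R^{-1/2}\int\vartheta_2(u/R)\,e^{iu^2/(20R)}\,e^{iuy}\,du .
\]
By van der Corput's lemma, $|h_R^{(l)}|\le C_lR^l$ on $\R$. The phase is stationary only for $y\in[-\frac15,-\frac1{10}]$. Choose $\eta_1\in C_c^\infty((-\frac14,\frac14))$ equal to one near this interval. Then $(1-\eta_1)h_R$ is bounded in the Schwartz space, uniformly in $R$. Testing the multiplier $\eta_1h_R$ on a function whose Fourier transform is $\eta$, we obtain
\[
 \|\eta_1h_R\|_{M_p}\gtrsim\|\widehat{\eta_1h_R}\|_p\ge\|\widehat{h_R}\|_p-C\gtrsim R^{1/p-1/2}.
\]

For $N\ge R^2$, define $m$ by $m(e^z)=h_R(N(z+i\sigma)/R)$. Its Mellin spectrum lies in $[N,2N]$. It is $O(1)$ on $\Sigma_\sigma$, and on the upper ray it is exponentially small in $N$, together with its derivatives in $z$. Therefore
\[
 \cH^{s,v}(m)\lesssim1+N^s(R/N)^{1/v}.
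\]
On the other hand, $\eta(Ry/\sqrt N)=1$ on the support of $\eta_1$. So \eqref{eq:equivalence} gives
\[
 \|m\|_{\cU}\gtrsim[m]_N\ge\|\eta(Ry/\sqrt N)h_R(y)\|_{M_p}\gtrsim R^{1/p-1/2}.
\]
If $s<1/v$, take $R=N^\varepsilon$ with a small $\varepsilon>0$. If $s<\frac1{2v}+\frac12(\frac1p-\frac12)$, take $R=\sqrt N$. In both cases $\|m\|_{\cU}/\cH^{s,v}(m)\to\infty$ as $N\to\infty$.
\end{proof}

If smoothness is measured in the operator norm itself, the characterization becomes exact.

\begin{corollary}\label{cor:holder}
Let $0<s<1$ and $m\in H^\infty(\Sigma_\sigma)$. The following are equivalent.
\begin{enumerate}
\item[(i)] There is $C$ such that $\|m(e^h\cL)-m(\cL)\|_{L^p\to L^p}\le C|h|^s$ for all $h\in\R$ and all symmetric contraction generators $\cL$.
\item[(ii)] The same holds for the generators $t\cD$, $t>0$.
\item[(iii)] $[m_j]_{2^j}=O(2^{-js})$.
\end{enumerate}
Each of them implies that $\|m\|_{\cU}<\infty$.
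\end{corollary}

\begin{proof}
Clearly (i) implies (ii). Under (ii), we have $\|m_j\|_{\cP}\le C\int|k_j(a)||a|^s\,da=O(2^{-js})$ for $j\ge1$. Then \eqref{eq:local-lower} gives (iii).

Under (iii), Theorem~\ref{thm:A} gives $\|m_j\|_{\cU}=O(2^{-js})$, and so $\|m\|_{\cU}<\infty$. In the logarithmic variable, $m_j(e^h\cdot)-m_j$ is the convolution of $m_j$ with a kernel of $L^1$ norm $O(\min\{1,2^j|h|\})$. Since $\|\cdot\|_{\cU}$ is dilation invariant, summation over $j$ gives (i).
\end{proof}

\subsection{Other extremal generators}\label{subsec:extremal}

Let $\mathcal O=-d^2/du^2+u\,d/du$ be the Ornstein--Uhlenbeck operator for the standard Gaussian measure on $\R$. Let $\Delta_d$ be the nonnegative Laplacian on $\R^d$.

\begin{corollary}\label{cor:extremal}
Theorem~\ref{thm:A} remains true if $\|m\|_{\cP}$ is replaced by either of the norms
\[
 \sup_{t>0}\|m(t\mathcal O)\|_{L^p\to L^p},\qquad
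 \sup_{d\ge1}\|m(\Delta_d)\|_{L^p(\R^d)\to L^p(\R^d)}.
\]
\end{corollary}

In particular, \eqref{eq:equivalence} and \eqref{eq:sandwich} describe the uniform Ornstein--Uhlenbeck multipliers studied in \cite{GCMST,HMM}. They also describe the radial Fourier multipliers whose $L^p$ norms are bounded independently of the dimension.

\begin{proof}
Both norms are dilation invariant and at most $\|m\|_{\cU}$. It suffices to show that each is at least the $L^p$ norm of $m(\cD)$.

The substitution $u=\ell-x/\ell$ turns $\ell^{-2}\mathcal O$ into an operator of the form
\[
 \cL_\ell=-\frac{d^2}{dx^2}-V_\ell'\frac d{dx}\qquad\text{on }L^2(I_\ell,e^{V_\ell}dx),
\]
with $I_\ell=\R$ and $V_\ell(x)=x-x^2/(2\ell^2)$. The radial part of $\Delta_{\ell+1}$ has the same form when the radius is written as $\ell+x$. In that case $I_\ell=(-\ell,\infty)$ and $V_\ell(x)=\ell\log(1+x/\ell)$. In both cases $V_\ell(x)\to x$ in $C^2_{\mathrm{loc}}$ as $\ell\to\infty$.

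Let $K_\ell=e^{V_\ell/2}\cL_\ell e^{-V_\ell/2}$, extended by zero to $L^2(\R)$, and let $K=-d^2/dx^2+1/4$. For $f\in C_c^\infty(\R)$ we have $K_\ell f\to Kf$. Hence $(K_\ell-i)^{-1}(K-i)f\to f$. Since $C_c^\infty(\R)$ is a core for $K$, the operators $K_\ell$ converge to $K$ in the strong resolvent sense. The function $m$ is bounded, and continuous near the spectrum $[1/4,\infty)$ of $K$. So $m(K_\ell)\to m(K)$ strongly.

For $f,g\in C_c^\infty(\R)$ and large $\ell$,
\[
 |\langle m(K_\ell)f,g\rangle|\le\|m(\cL_\ell)\|_{L^p\to L^p}\,
 \|e^{(1/p-1/2)V_\ell}f\|_{L^p(\R)}\,\|e^{(1/p'-1/2)V_\ell}g\|_{L^{p'}(\R)} .
\]
Letting $\ell\to\infty$ gives $\|m(\cD)\|_{L^p\to L^p}\le\liminf_\ell\|m(\cL_\ell)\|_{L^p\to L^p}$.
\end{proof}

\end{document}
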